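\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\Bignorm}[1]{\Bigl\Vert#1\Bigr\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\HI}{H^\infty}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Contractions on $L^p$ with finite peripheral spectrum]
{Functional calculus for contractions on $L^p$ with finite peripheral spectrum}
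\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $1<p<\infty$ and let $E$ be a finite subset of the unit circle. Bouabdillah and Le Merdy showed that a Ritt$_E$ operator on $L^p$ has a bounded polygonal functional calculus if it is a contractively regular operator, or if it is both polynomially bounded and $R$-Ritt$_E$. We settle the case of arbitrary contractions. Every Ritt$_E$ contraction on $L^p$ is polynomially bounded. It even has a bounded functional calculus on the union of a polygon and of arbitrarily small discs tangent to the circle at the points of $E$. It has a bounded polygonal functional calculus exactly when it is $R$-Ritt$_E$. For each $p\neq2$ this may fail, even if all the powers of the contraction have regular norm at most $1+\varepsilon$. Along the way we prove that the negative generator of any contraction semigroup on $L^p$ has a bounded $\HI(\Sigma_\theta)$ functional calculus for all $\theta>\frac\pi2$, that $\theta=\frac\pi2$ is allowed if the semigroup is bounded analytic, and that such analytic semigroups may fail maximal regularity.
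\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a bounded operator on a complex Banach space $X$, and let $U\subset\C$ be a bounded open set with $\sigma(T)\subset\overline U$. We are concerned with inequalities
\begin{equation}\label{VN}
\norm{\phi(T)}\leq K\norm{\phi}_{\infty,U}\qquad\text{for all polynomials }\phi,
\end{equation}
where $\norm{\phi}_{\infty,U}=\sup_U|\phi|$. The operator $T$ is polynomially bounded when (\ref{VN}) holds for the unit disc $U=\D$. It has a bounded polygonal functional calculus when one can take for $U$ an open convex polygon contained in $\D$.

The second property forces a resolvent condition. Let $E=\{\xi_1,\ldots,\xi_N\}$ be a subset of $\T=\partial\D$. Following \cite{BLM}, $T$ is called Ritt$_E$ if $\sigma(T)\subset\overline\D$ and the set
\begin{equation}\label{RittSet}
\Bigl\{(z-T)^{-1}\prod_{j=1}^N(\xi_j-z)\,:\,1<|z|<2\Bigr\}
\end{equation}
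is bounded. It is called $R$-Ritt$_E$ if this set is $R$-bounded. The case $E=\{1\}$ is that of Ritt and $R$-Ritt operators. An operator with a bounded polygonal functional calculus is Ritt$_E$ for some $E$. On Hilbert space the converse holds for all contractions, by von Neumann's inequality and a theorem of de Laubenfels \cite{dL}. Bouabdillah and Le Merdy extended this in two ways \cite[Theorem 4.7 and Corollary 3.10]{BLM}.

\begin{theorem}[Bouabdillah--Le Merdy]\label{Known}
A Ritt$_E$ operator $T\colon X\to X$ has a bounded polygonal functional calculus under either of the following assumptions.
\begin{itemize}
\item[(i)] $X=L^p$ with $1<p<\infty$, and $T$ is contractively regular (for instance, a positive contraction).
\item[(ii)] $T$ is polynomially bounded and $R$-Ritt$_E$.
\end{itemize}
\end{theorem}

Later work on Ritt$_E$ operators deals with square functions \cite{Bo}, commuting families \cite{LR1,LR2,MPR} and maximal inequalities \cite{PR}. The purpose of this paper is to determine what remains of Theorem \ref{Known}, (i), when $T$ is only assumed to be a contraction.

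Our first main result is Theorem \ref{Main}: \emph{every Ritt$_E$ contraction $T$ on $L^p$, $1<p<\infty$, is polynomially bounded}. More precisely, there is a polygon $\Delta\subset\D$ such that for every $a\in(0,1]$, inequality (\ref{VN}) holds with $U$ equal to
\begin{equation}\label{Rounded}
\Delta_a=\Delta\cup\bigcup_{j=1}^N D\bigl((1-a)\xi_j,a\bigr).
\end{equation}
Here $D(z,a)$ is the open disc with centre $z$ and radius $a$. Thus for contractions on $L^p$, polynomial boundedness can be removed from the assumptions of Theorem \ref{Known}, (ii), and \emph{a Ritt$_E$ contraction on $L^p$ has a bounded polygonal functional calculus if and only if it is $R$-Ritt$_E$} (Corollary \ref{Char}). We also obtain a bounded polygonal functional calculus for every operator on $L^p$ whose numerical range lies in the closure of a polygon contained in $\D$ (Corollary \ref{NumRange}).

Our second main result, Theorem \ref{Counter}, shows that the discs in (\ref{Rounded}) cannot be deleted. \emph{For all $p\neq2$, all $E$ and all $\varepsilon>0$, there is a Ritt$_E$ contraction on $L^p(0,1)$ with no bounded polygonal functional calculus, all of whose powers have regular norm at most $1+\varepsilon$.} So Theorem \ref{Known}, (i), is sharp, and $R$-boundedness is needed in Theorem \ref{Known}, (ii), even for contractions on $L^p$. That it is needed on some Banach space was known from \cite{LLM}.

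Both results come from theorems on semigroups. If $-A$ generates a \emph{positive} contraction semigroup on $L^p$, dilation and transference give $A$ a bounded $\HI(\Sigma_\theta)$ functional calculus for all $\theta>\frac\pi2$. If the semigroup is also bounded analytic, one can take some $\theta<\frac\pi2$, and $A$ has maximal regularity; see \cite{KW,W2} and \cite[Chapter 10]{HVVW}. To our knowledge it was open whether positivity can be dropped from these statements. We refer to Fackler's survey \cite{Fa} for this circle of problems. A recent approach to maximal regularity without dilations \cite{EGH} assumes contractivity on the whole $L^p$-scale. In Theorem \ref{Semigroup} we show that contractivity on a single $L^p$ gives all angles $\theta>\frac\pi2$, and gives $\theta=\frac\pi2$ in the analytic case. In Corollary \ref{NoMR} we show that it gives neither a smaller angle nor maximal regularity.

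Section 2 contains inequalities for a single contraction. They are applied to semigroups in Section 3, and the first main result is deduced in Section 4. The counterexample is constructed in Section 5.

\section{Contractions on $L^p$-spaces}

\subsection{Notation and background}\label{Background}
We write $R(z,T)=(z-T)^{-1}$ and $\Sigma_\theta=\{\lambda\neq0:|\arg\lambda|<\theta\}$. For sectorial operators and their functional calculus we follow \cite{Haa,HVVW}. In particular, $A$ has a bounded $\HI(\Sigma_\theta)$ functional calculus if it is sectorial of type $<\theta$ and $\norm{\phi(A)}\leq K\norm{\phi}_{\infty,\Sigma_\theta}$ for all $\phi\in\HI(\Sigma_\theta)$ with power decay at $0$ and $\infty$. Recall that $A$ is sectorial of type $<\frac\pi2$ exactly when $(e^{-tA})_{t\geq0}$ is bounded analytic, that is, bounded with $\sup_{t>0}\norm{tAe^{-tA}}<\infty$.

Throughout, $L^p=L^p(\Omega,\mu)$ is the complex $L^p$-space of an arbitrary measure space, $1<p<\infty$ and $q=p/(p-1)$. Adjoints refer to the pairing $\ip fg=\int f\overline g\,d\mu$, which we extend in the obvious way to functions with values in the Euclidean space $\C^n$. By the Marcinkiewicz--Zygmund theorem, a contraction $S$ on $L^p$, acting coordinatewise, is a contraction on $L^p(\C^n)$:
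\begin{equation}\label{MZ}
\Bignorm{\Bigl(\sum_l|Sh_l|^2\Bigr)^{\frac12}}_p\leq\Bignorm{\Bigl(\sum_l|h_l|^2\Bigr)^{\frac12}}_p.
\end{equation}
A set $\mathcal F\subset B(L^p)$ is $R$-bounded if and only if there is a constant $K$ such that
\begin{equation}\label{Rbdd}
\Bignorm{\Bigl(\sum_l|S_lh_l|^2\Bigr)^{\frac12}}_p\leq K\Bignorm{\Bigl(\sum_l|h_l|^2\Bigr)^{\frac12}}_p
\end{equation}
for all finite families $S_l\in\mathcal F$ and $h_l\in L^p$. The regular norm $\norm S_{\rm reg}$ is the least $K$ such that $\norm{\sup_l|Sh_l|}_p\leq K\norm{\sup_l|h_l|}_p$ for all finite families. It is also the least norm of a positive operator dominating $S$. Contractively regular means that $\norm{S}_{\rm reg}\leq 1$.

We will use the following results from \cite{BLM}, where $T\in B(L^p)$ and $A_j=I-\overline{\xi_j}T$. For $0<s<1$, the set $E_s$ is the interior of the convex hull of $D(0,s)\cup E$. It is contained in some polygon $\Delta\subset\D$.

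\begin{itemize}
\item[(F1)] $T$ is Ritt$_E$ if and only if $\sigma(T)\subset\D\cup E$ and each $A_j$ is sectorial of type $<\frac\pi2$. In this case there is $s<1$ such that $\sigma(T)\subset E_s\cup E$ and $\norm{R(z,T)}\leq C/\dist(z,E)$ on $D(0,2)\setminus(E_s\cup E)$. See \cite[Lemma 2.8, Remarks 2.7 and 2.9]{BLM}.
\item[(F2)] A Ritt$_E$ operator on $L^p$ with a bounded polygonal functional calculus is $R$-Ritt$_E$. See \cite[Proposition 3.5, Remarks 3.8 and 3.12]{BLM}.
\item[(F3)] If $T$ is Ritt$_E$ and each $A_j$ has a bounded $\HI(\Sigma_{\theta})$ functional calculus for some $\theta<\frac\pi2$, then $T$ has a bounded polygonal functional calculus. See \cite[Theorem 4.3]{BLM}.
\end{itemize}

\subsection{The defect of a contraction}
In the rest of this section $p>2$, and implicit constants depend only on $p$. For a scalar or a vector $a$, put $Ja=|a|^{p-2}a$. Given a contraction $S$ on $L^p$ and $x\in L^p(\C^2)$, we define the \emph{defect}
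$$
\delta_S(x)=\re\ip{(I-S)x}{Jx}=\norm x_p^p-\re\ip{Sx}{Jx}.
$$
It is nonnegative, by (\ref{MZ}). For scalar or $\C^2$-valued $h\in L^p$ and $k\in L^q$, let
$$
N_x(h)=\int\bigl(|x|^{p-2}|h|^2+|h|^p\bigr)d\mu,\qquad
N_x^*(k)=\int\bigl(|x|^{p-1}+|k|\bigr)^{q-2}|k|^2\,d\mu,
$$
the last integrand being $0$ where $k=0$. Such shifted powers are familiar from the theory of the $p$-Laplacian, see e.g.\ \cite{DE}. Since $q<2$,
\begin{equation}\label{Mono}
|v|\leq|x|\ \text{a.e.}\quad\Longrightarrow\quad N_x^*(k)\leq N_v^*(k).
\end{equation}

\begin{lemma}\label{Defect}
Let $S$ be a contraction on $L^p$ and let $x\in L^p(\C^2)$.
\begin{itemize}
\item[(a)] $N_x\bigl((I-S)x\bigr)+N_x^*\bigl((I-S^*)Jx\bigr)\lesssim\delta_S(x)$.
\item[(b)] For every $\varepsilon>0$ there is $C_\varepsilon=C(p,\varepsilon)$ such that
$$
|\ip hk|\leq\varepsilon N_x(h)+C_\varepsilon N_x^*(k),\qquad h\in L^p,\ k\in L^q.
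$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $a,b\in\C^2$, let $Y(a,b)=\frac1p|a|^p+\frac1q|b|^q-\re(a|b)$. Then $Y(a+h,Ja)$ is the first order Taylor remainder of $\frac1p|\cdot|^p$ at $a$, and $Y(a,Ja+k)$ is that of $\frac1q|\cdot|^q$ at $Ja$. The real Hessians of these two functions at $z\neq0$ are bounded below by $|z|^{p-2}$ and $(q-1)|z|^{q-2}$, respectively. Hence
\begin{align}
Y(a+h,Ja)&\geq|h|^2\int_0^1(1-t)|a+th|^{p-2}dt\gtrsim|a|^{p-2}|h|^2+|h|^p,\label{Y1}\\
Y(a,Ja+k)&\geq\tfrac{q-1}2\bigl(|a|^{p-1}+|k|\bigr)^{q-2}|k|^2.\notag
\end{align}
The last inequality in (\ref{Y1}) follows from homogeneity and compactness. On the other hand, $\norm{Sx}_p^p$ and $\norm{S^*Jx}_q^q$ are at most $\norm x_p^p$. Therefore both $\int Y(Sx,Jx)\,d\mu$ and $\int Y(x,S^*Jx)\,d\mu$ are at most $\delta_S(x)$, and (a) follows.

(b) Where $0<|k|\leq|x|^{p-1}$, use $|hk|\leq\varepsilon|x|^{p-2}|h|^2+(4\varepsilon)^{-1}|x|^{2-p}|k|^2$ and note that $2-p=(p-1)(q-2)$. Where $|k|>|x|^{p-1}$, use $|hk|\leq\varepsilon|h|^p+C_\varepsilon|k|^q$.
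\end{proof}

\subsection{A weighted von Neumann inequality}
For a measurable $w\geq0$, write $\norm h_w=(\int|h|^2w\,d\mu)^{1/2}$. The next lemma says that a contraction with a small defect at $x$ is close to being a contraction on $L^2(|x|^{p-2}\mu)$. Its first step is the classical passage from vector-valued to weighted inequalities, due to Maurey and Rubio de Francia, see \cite[Chapter VI]{GR}.

\begin{lemma}\label{Weight}
Let $S$ be a contraction on $L^p$, let $x\in L^p(\C^2)$, and put $w=|x|^{p-2}$ and $\delta=\delta_S(x)$. There is a measurable $\rho\geq0$ such that for all $h\in L^p$ and $0<\varepsilon\leq1$,
\begin{equation}\label{W1}
\norm{Sh}_w^2\leq\norm h_w^2+\norm h_\rho^2
\end{equation}
and
\begin{equation}\label{W2}
\norm h_\rho^2\leq\varepsilon\norm h_w^2+C_p\,\varepsilon^{-2}\delta^{1-2/p}\norm h_p^2.
\end{equation}
In particular,
\begin{equation}\label{W3}
\norm{Sh}_w+\norm{Sh}_p\lesssim(1+\delta)\bigl(\norm h_w+\norm h_p\bigr).
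\end{equation}
\end{lemma}

\begin{proof}
Let $r=p/(p-2)$ be the conjugate exponent of $p/2$. Then $w^r=|x|^p$ and $w^{r-1}=|x|^2$. The set $\mathcal K=\{v\in L^r:v\geq0,\ \norm v_r\leq\norm w_r\}$ is convex and weakly compact. The functions
$$
v\longmapsto\sum_l\bigl(\norm{h_l}_v^2-\norm{Sh_l}_w^2\bigr),
$$
indexed by finite families $(h_l)$ in $L^p$, form a convex cone of weakly continuous affine functions on $\mathcal K$. Each has a nonnegative maximum, by (\ref{MZ}) and the duality between $L^r$ and $L^{p/2}$. By Ky Fan's minimax lemma, there is $\widetilde w\in\mathcal K$ such that $\norm{Sh}_w\leq\norm h_{\widetilde w}$ for all $h\in L^p$. Thus (\ref{W1}) holds with $\rho=(\widetilde w-w)_+$.

Applying the inequality $\norm{Sh}_w\leq\norm h_{\widetilde w}$ to the two coordinates of $x$, we find
$$
\int\widetilde w|x|^2\geq\int w|Sx|^2\geq2\re\ip{Sx}{wx}-\int w|x|^2=\int w|x|^2-2\delta.
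$$
Since $\norm{\widetilde w}_r\leq\norm w_r$, this gives
$$
\int\bigl(\widetilde w^{\,r}-w^r-rw^{r-1}(\widetilde w-w)\bigr)d\mu\leq2r\delta.
$$
The integrand is nonnegative by convexity. On $G=\{\rho>\varepsilon w\}$ it equals
$$
r(r-1)\rho^2\int_0^1(1-t)(w+t\rho)^{r-2}dt\gtrsim\rho^2(w+\rho)^{r-2}\geq\Bigl(\frac{\rho}{w+\rho}\Bigr)^2\rho^r\geq\frac{\varepsilon^2}4\rho^r.
$$
Hence $\norm{\rho1_G}_r\lesssim(\delta/\varepsilon^2)^{1/r}\leq\varepsilon^{-2}\delta^{1/r}$. We obtain (\ref{W2}) by using H\"older's inequality on $G$, and $\rho\leq\varepsilon w$ off $G$. The choice $\varepsilon=1$ gives (\ref{W3}).
\end{proof}

The error term in (\ref{W1}) is summable along orbits which decay quickly in $L^p$. This leads to the following inequality.

\begin{proposition}\label{WVN}
Let $S,x,w$ be as in Lemma \ref{Weight}, with $\delta_S(x)\leq1$. Let $h\in L^p$ satisfy $\norm h_w\leq1$ and $\norm{S^nh}_p\leq(n+1)^{-9}$ for all $n\geq0$. Then for every polynomial $\Phi$,
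$$
\norm{\Phi(S)h}_w+\norm{\Phi(S)h}_p\lesssim\norm\Phi_{\infty,\D}.
$$
If $\norm S<1$, the same holds for all $\Phi\in\HI(\D)$.
\end{proposition}

\begin{proof}
Write $\Phi(z)=\sum_na_nz^n$ and assume that $\norm\Phi_{\infty,\D}=1$. Then $|a_n|\leq1$, so the bound on $\norm{\Phi(S)h}_p$ is immediate.

Put $X_n=\norm{S^nh}_w^2+C_p$. By (\ref{W2}) with $\varepsilon=(n+1)^{-6}$, we have $\norm{S^nh}_\rho^2\leq(n+1)^{-6}X_n$. Then (\ref{W1}) gives $X_{n+1}\leq(1+(n+1)^{-6})X_n$. Hence $X_n\lesssim1$ and
\begin{equation}\label{Decay}
\norm{S^nh}_\rho\lesssim(n+1)^{-3}.
\end{equation}

Let $\iota\colon L^p\to L^2(w\mu)$ and $\iota'\colon L^p\to L^2(\rho\mu)$ be the natural maps. By (\ref{W1}), the map $(\iota f,\iota'f)\mapsto\iota Sf$ is a well-defined contraction from a subspace of $L^2(w\mu)\oplus_2L^2(\rho\mu)$ into $L^2(w\mu)$. Extend it to a contraction on the whole direct sum. We obtain contractions $S_0$ on $L^2(w\mu)$ and $V\colon L^2(\rho\mu)\to L^2(w\mu)$ such that $\iota S=S_0\iota+V\iota'$. By induction,
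$$
\iota S^n=S_0^n\iota+\sum_{k=0}^{n-1}S_0^{n-1-k}V\iota'S^k.
$$
Consequently,
$$
\iota\Phi(S)h=\Phi(S_0)\iota h+\sum_{k\geq0}\Phi_k(S_0)V\iota'S^kh,\qquad\text{where}\quad\Phi_k(z)=\sum_{n>k}a_nz^{n-1-k}.
$$
We have $\norm{\Phi_k}_{\infty,\D}\leq k+2$. Von Neumann's inequality for $S_0$ and (\ref{Decay}) now yield
$$
\norm{\Phi(S)h}_w\lesssim1+\sum_{k\geq0}(k+2)(k+1)^{-3}\lesssim1.
$$
The last assertion follows by approximating $\Phi$ by its Fej\'er means, since the seminorm $\norm\cdot_w$ is continuous on $L^p$.
\end{proof}

\section{$\HI$ functional calculus for contraction semigroups}

This section is devoted to the following result.

\begin{theorem}\label{Semigroup}
Let $1<p<\infty$ and let $-A$ generate a $C_0$-semigroup of contractions on $L^p$.
\begin{itemize}
\item[(i)] For every $\theta\in(\frac\pi2,\pi)$, $A$ has a bounded $\HI(\Sigma_\theta)$ functional calculus, with a constant depending only on $p$ and $\theta$.
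\item[(ii)] If the semigroup is bounded analytic, then $A$ has a bounded $\HI(\Sigma_{\pi/2})$ functional calculus.
\end{itemize}
\end{theorem}

In (ii), contractivity is only assumed for real times. We will prove a uniform estimate for bounded generators, for which $\phi(A)$ is given by the Dunford--Riesz calculus.

\begin{proposition}\label{Bounded}
Let $1<p<\infty$ and $A\in B(L^p)$. Assume that for some $\omega>0$ we have $\norm{e^{-tA}}\leq e^{-\omega t}$ for all $t\geq0$.
\begin{itemize}
\item[(i)] If $\frac\pi2<\theta<\pi$, then $\norm{\phi(A)}\leq C(p,\theta)\norm\phi_{\infty,\Sigma_\theta}$ for all $\phi\in\HI(\Sigma_\theta)$.
\item[(ii)] If $\sup_{t>0}\norm{tAe^{-tA}}\leq M$, then $\norm{\phi(A)}\leq C(p,M)\norm\phi_{\infty,\Sigma_{\pi/2}}$ for all $\phi\in\HI(\Sigma_{\pi/2})$.
\end{itemize}
\end{proposition}

For $p=2$ this is von Neumann's inequality for the half-plane. The case $p<2$ follows from the case $p>2$ by taking adjoints. Until the end of the proof we therefore assume that $p>2$ and that $A$ is as in Proposition \ref{Bounded}.

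\subsection{An energy estimate}
Write $T_s=e^{-sA}$ and $\delta_s=\delta_{T_s}$. We work with the subordinated generator
$$
B=\int_0^\infty(I-T_s)\,\frac{ds}{s^{3/2}}=2\sqrt\pi\,A^{1/2},
$$
whose spectrum lies in $\Sigma_{\pi/2}$, and with the energy
$$
\mathcal E(x)=\re\ip{Bx}{Jx}=\int_0^\infty\delta_s(x)\,\frac{ds}{s^{3/2}}\geq0,\qquad x\in L^p(\C^2).
$$
Since $(I-T_s)^2=2(I-T_s)-(I-T_{2s})$, we also have
\begin{equation}\label{Square}
(2-\sqrt2)\ip{Bu}g=\int_0^\infty\ip{(I-T_s)u}{(I-T_s^*)g}\,\frac{ds}{s^{3/2}},\qquad u\in L^p,\ g\in L^q.
\end{equation}

The proof below uses the heat flow method, which Carbonaro and Dragi\v cevi\'c \cite{CD} applied to symmetric contraction semigroups with a Bellman function of Nazarov and Treil. We use a different function, namely a partial Legendre transform of $\frac1p|\cdot|^p$ on $\C^2$. Its derivative along the flow can be estimated by defects alone.

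\begin{proposition}\label{Energy}
Let $f\in L^p$ and $g\in L^q$, and put $f_t=e^{-tB}f$ and $g_t=e^{-tB^*}g$. There is a continuous map $x\colon[0,\infty)\to L^p(\C^2)$ such that the first coordinate of $x(t)$ is $f_t$, the second coordinate of $Jx(t)$ is $g_t$, and
$$
\int_0^\infty\mathcal E(x(t))\,dt\leq C_p\bigl(\norm f_p^p+\norm g_q^q\bigr).
$$
\end{proposition}

\begin{proof}
For $a,b\in\C$, define
$$
L(a,b)=\sup_{u\in\C}\Bigl(\re(u\overline b)-\frac1p\bigl(|a|^2+|u|^2\bigr)^{p/2}\Bigr).
$$
Then
\begin{equation}\label{Lbounds}
-\tfrac1p|a|^p\leq L(a,b)\leq\tfrac1q|b|^q.
\end{equation}
By strict concavity, the supremum is attained at a unique point $u=u(a,b)$. This point depends continuously on $(a,b)$, and is characterised by the fact that the second coordinate of $J(a,u)$ is $b$. Write $J(a,u)=(k,b)$. Since $|b|=|(a,u)|^{p-2}|u|$, we have
\begin{equation}\label{Sizes}
|u|\leq|b|^{q-1}\leq|(a,u)|\qquad\text{and}\qquad|k|\lesssim|a|^{p-1}+|b|.
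\end{equation}
By the envelope theorem, $L$ is of class $C^1$, with real gradients $\nabla_aL=-k$ and $\nabla_bL=u$. By (\ref{Sizes}), the associated superposition operators $(f,g)\mapsto u(f,g)$ and $(f,g)\mapsto k(f,g)$ are continuous from $L^p\times L^q$ into $L^p$ and $L^q$, respectively. Hence $(f,g)\mapsto\int L(f,g)\,d\mu$ is a $C^1$ function on $L^p\times L^q$, and it can be differentiated under the integral sign.

Put $u_t=u(f_t,g_t)$ and $x(t)=(f_t,u_t)$, so that $Jx(t)=(k_t,g_t)$ with $k_t=k(f_t,g_t)$. Then
\begin{equation}\label{Derivative}
\frac d{dt}\int L(f_t,g_t)\,d\mu=\re\ip{Bf_t}{k_t}-\re\ip{Bu_t}{g_t}=\mathcal E(x(t))-2\re\ip{Bu_t}{g_t}.
\end{equation}
To estimate the last term, let $v(t)=(0,|g_t|^{q-2}g_t)$. Then $Jv(t)=(0,g_t)$, and $|v(t)|\leq|x(t)|$ by (\ref{Sizes}). Using Lemma \ref{Defect}, (b), together with (\ref{Mono}), and then Lemma \ref{Defect}, (a), we get
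\begin{align*}
|\ip{(I-T_s)u_t}{(I-T_s^*)g_t}|
&\leq\varepsilon N_{x(t)}\bigl((I-T_s)u_t\bigr)+C_\varepsilon N^*_{v(t)}\bigl((I-T_s^*)g_t\bigr)\\
&\lesssim\varepsilon\,\delta_s(x(t))+C_\varepsilon\,\delta_s(v(t)).
\end{align*}
We insert this in (\ref{Square}) and choose $\varepsilon$ small, depending only on $p$. The result is
$$
2|\ip{Bu_t}{g_t}|\leq\tfrac12\mathcal E(x(t))+C\,\mathcal E(v(t)).
$$
Moreover,
$$
0\leq\mathcal E(v(t))=\re\ip{|g_t|^{q-2}g_t}{B^*g_t}=-\frac1q\frac d{dt}\norm{g_t}_q^q.
$$
Thus (\ref{Derivative}) implies that
$$
\frac12\mathcal E(x(t))\leq\frac d{dt}\Bigl(\int L(f_t,g_t)\,d\mu-\frac Cq\norm{g_t}_q^q\Bigr).
$$
We conclude by integrating, using (\ref{Lbounds}) and $\norm{g_t}_q\leq\norm g_q$.
\end{proof}

\subsection{Estimates at a single scale}
For $x\in L^p(\C^2)$, we write $x=(x_1,x_2)$ and $Jx=(y_1,y_2)$. In cases (i) and (ii) of Proposition \ref{Bounded}, respectively, we let
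$$
\psi(\lambda)=\frac{\lambda(1-e^{-\lambda})}{(1+\lambda)^2}\qquad\text{and}\qquad\psi(\lambda)=m(\lambda)^2(1-e^{-\lambda})^{11},
$$
where $m(\lambda)=(1-e^{-\lambda})/\lambda=\int_0^1e^{-r\lambda}dr$. Implicit constants may now depend on $(p,\theta)$ in case (i), and on $(p,M)$ in case (ii).

\begin{lemma}\label{Scale}
In both cases there is a function $\kappa\geq0$ on $(0,\infty)$, depending at most on $\theta$, such that $\int_0^\infty(1+\sqrt r)\kappa(r)\,dr<\infty$ and
\begin{equation}\label{ScaleEst}
|\ip{\phi(A)\psi(sA)x_1}{y_2}|\lesssim\int_0^\infty\bigl(\delta_s(x)+\delta_{sr}(x)\bigr)\kappa(r)\,dr
\end{equation}
for all $s>0$, all $x\in L^p(\C^2)$ and all $\phi$ in the unit ball of $\HI(\Sigma_\theta)$, respectively of $\HI(\Sigma_{\pi/2})$.
\end{lemma}

\begin{proof}
Replacing $A$ by $sA$ and $\phi$ by $\phi(\cdot/s)$, we may assume that $s=1$.

\smallskip
\emph{Case} (i). Fix $\nu\in(\frac\pi2,\theta)$ and let $F(\lambda)=\phi(\lambda)\lambda(1+\lambda)^{-2}$. By Cauchy's theorem, $\int_{\partial\Sigma_\nu}F(z)\frac{dz}z=0$. For $\re z<0$ we have $R(z,A)-z^{-1}=\int_0^\infty e^{zr}(I-T_r)\,dr$. Hence
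$$
\phi(A)\psi(A)=\frac1{2\pi i}\int_{\partial\Sigma_\nu}\int_0^\infty F(z)e^{zr}(I-T_1)(I-T_r)\,dr\,dz.
$$
By Lemma \ref{Defect},
$$
|\ip{(I-T_r)x_1}{(I-T_1^*)y_2}|\lesssim\delta_r(x)+\delta_1(x).
$$
This gives (\ref{ScaleEst}) with $\kappa(r)=\int_0^\infty t(1+t)^{-2}e^{-rt|\cos\nu|}dt$. By Fubini's theorem,
$$
\int_0^\infty(1+\sqrt r)\kappa(r)\,dr\lesssim\int_0^\infty\frac{1+t^{-1/2}}{(1+t)^2}\,dt<\infty.
$$

\smallskip
\emph{Case} (ii). We take $\kappa=1_{(0,1)}$. Both sides of (\ref{ScaleEst}) are homogeneous of degree $p$ in $x$, and $\delta_1(x)>0$ for $x\neq0$. So we may assume that
\begin{equation}\label{Normal}
\delta_1(x)+\int_0^1\delta_r(x)\,dr=1.
\end{equation}
Put $S=T_1$, $w=|x|^{p-2}$, $F=\phi m^2$ and $h=(I-S)^{10}x_1$. Then
$$
\ip{\phi(A)\psi(A)x_1}{y_2}=\ip{F(A)h}{(I-S^*)y_2}.
$$
In view of Lemma \ref{Defect}, it suffices to prove that
\begin{equation}\label{Goal}
\norm{F(A)h}_w+\norm{F(A)h}_p\lesssim1.
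\end{equation}

Lemma \ref{Defect}, (a), gives $\norm{(I-S)x_1}_w+\norm{(I-S)x_1}_p\lesssim1$. Hence $\norm h_w+\norm h_p\lesssim1$, by (\ref{W3}). For $n\geq1$, the operator
$$
S^n(I-S)^9=m(A)^9(AT_{n/9})^9
$$
has norm at most $(9M/n)^9$. Thus $\norm{S^nh}_p\lesssim(n+1)^{-9}$ for all $n\geq0$. Since $\norm S<1$, Proposition \ref{WVN} yields
\begin{equation}\label{Disc}
\norm{\Phi(S)h}_w+\norm{\Phi(S)h}_p\lesssim\norm\Phi_{\infty,\D},\qquad\Phi\in\HI(\D).
\end{equation}

We pass from the disc to the half-plane by periodisation. For $\re\lambda>0$ we have $|m(\lambda)|\leq\min(1,2/|\lambda|)$, whence $\sum_{k\in\Z}|m(\lambda+2\pi ik)|^2\leq3$. For $0\leq r<1$, the formula
$$
\Phi_r(e^{-\lambda})=\sum_{k\in\Z}F(\lambda+2\pi ik)\,e^{r(\lambda+2\pi ik)},\qquad\re\lambda>0,
$$
therefore defines a holomorphic function on $\D\setminus\{0\}$, with $|\Phi_r(z)|\leq3|z|^{-r}$. Since $r<1$, the singularity at $0$ is removable, and the maximum principle gives $\norm{\Phi_r}_{\infty,\D}\leq3$. Termwise integration shows that $F(\lambda)=\int_0^1e^{-r\lambda}\Phi_r(e^{-\lambda})\,dr$. Consequently,
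$$
F(A)h=\int_0^1T_r\Phi_r(S)h\,dr.
$$
By (\ref{Disc}), and by (\ref{W3}) applied to $T_r$, the left-hand side of (\ref{Goal}) is at most a constant times $\int_0^1(1+\delta_r(x))\,dr$. This integral is at most $2$, by (\ref{Normal}).
\end{proof}

\subsection{From the energy estimate to the functional calculus}

\begin{proof}[Proof of Proposition \ref{Bounded}]
Let $\phi$ have norm at most $1$. In both cases, $\psi$ is positive on $(0,\infty)$ and $|\psi(\lambda)|\lesssim\min(1,|\lambda|)$ on $\Sigma_{\pi/2}$. By scaling and analytic continuation, $\int_0^\infty\psi(s\lambda)s^{-3/2}ds$ is a positive multiple of $\lambda^{1/2}$ on $\Sigma_{\pi/2}$. So $\int_0^\infty\psi(sA)s^{-3/2}ds=cB$ for a numerical constant $c>0$. Also,
$$
\int_0^\infty\delta_{sr}(x)\,\frac{ds}{s^{3/2}}=\sqrt r\,\mathcal E(x).
$$
Integrating (\ref{ScaleEst}) against $s^{-3/2}ds$, we obtain
$$
|\ip{\phi(A)Bx_1}{y_2}|\lesssim\mathcal E(x),\qquad x\in L^p(\C^2).
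$$
Let $f\in L^p$ and $g\in L^q$ be unit vectors. We apply this estimate to the functions $x(t)$ of Proposition \ref{Energy}. Since $2\int_0^\infty Be^{-2tB}dt=I$, we get
\[
|\ip{\phi(A)f}g|\leq2\int_0^\infty|\ip{\phi(A)Bf_t}{g_t}|\,dt\lesssim\int_0^\infty\mathcal E(x(t))\,dt\lesssim1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Semigroup}]
For $0<\varepsilon<1$, consider the bounded operator
$$
A_\varepsilon=(A+\varepsilon)(I+\varepsilon A)^{-1}=\varepsilon I+\frac{1-\varepsilon^2}\varepsilon\bigl(I-(I+\varepsilon A)^{-1}\bigr).
$$
Since $(I+\varepsilon A)^{-1}$ is a contraction, $\norm{e^{-tA_\varepsilon}}\leq e^{-\varepsilon t}$. It is standard that the $A_\varepsilon$ are uniformly sectorial, of the same type as $A$, and that $\phi(A_\varepsilon)\to\phi(A)$ as $\varepsilon\to0$ whenever $\phi$ has power decay at $0$ and $\infty$; see \cite[Sections 2.1 and 2.6]{Haa}. In case (ii), uniform sectoriality gives $\sup_{\varepsilon,t}\norm{tA_\varepsilon e^{-tA_\varepsilon}}<\infty$. It remains to apply Proposition \ref{Bounded} to $A_\varepsilon$ and to let $\varepsilon\to0$.
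\end{proof}

\begin{corollary}\label{Sector}
Let $1<p<\infty$ and $0<\alpha<\frac\pi2$. Assume that $-A$ generates an analytic $C_0$-semigroup on $L^p$ such that $\norm{e^{-zA}}\leq1$ for all $z\in\Sigma_\alpha$. Then $A$ has a bounded $\HI(\Sigma_\theta)$ functional calculus for every $\theta>\frac\pi2-\alpha$.
\end{corollary}

\begin{proof}
We use the following result of Kalton and Weis \cite[Proposition 5.1 and Theorem 5.3]{KW}: if an operator on $L^p$ has a bounded $\HI$ functional calculus, then the infimum of the admissible angles equals its angle of $R$-sectoriality. (In the non-injective case one restricts to the closure of the range.) By Theorem \ref{Semigroup}, (i), the operators $e^{\pm i\beta}A$ have angle of $R$-sectoriality at most $\frac\pi2$ for every $0\leq\beta<\alpha$. So $A$ has angle of $R$-sectoriality at most $\frac\pi2-\alpha$. We conclude by applying the same result to $A$.
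\end{proof}

\section{Ritt$_E$ contractions on $L^p$-spaces}

We fix $E=\{\xi_1,\ldots,\xi_N\}\subset\T$, and recall that $\Delta_a$ is defined by (\ref{Rounded}).

\begin{theorem}\label{Main}
Let $1<p<\infty$ and let $T\colon L^p\to L^p$ be a Ritt$_E$ contraction. There is a polygon $\Delta\subset\D$, with $\sigma(T)\subset\overline\Delta$, such that for every $a\in(0,1]$ there is a constant $K_a$ with
$$
\norm{\phi(T)}\leq K_a\norm\phi_{\infty,\Delta_a}\qquad\text{for all polynomials }\phi.
$$
In particular, $T$ is polynomially bounded.
\end{theorem}

Together with Theorem \ref{Known}, (ii), and (F2), this gives the following characterisation.

\begin{corollary}\label{Char}
A Ritt$_E$ contraction on $L^p$, $1<p<\infty$, has a bounded polygonal functional calculus if and only if it is $R$-Ritt$_E$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{Main}]
Take $s$ as in (F1) and a polygon $\Delta$ with $E_s\subset\Delta\subset\D$. Fix $a\in(0,1]$, put $D_j=D((1-a)\xi_j,a)$, and let $\phi$ be a polynomial with $\norm\phi_{\infty,\Delta_a}\leq1$. The implicit constants below do not depend on $\phi$.

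Consider the entire functions
$$
g_j(\lambda)=\xi_j\bigl(1-a+ae^{-\lambda/a}\bigr)\qquad\text{and}\qquad\tau_j(z)=g_j(1-\overline{\xi_j}z).
$$
The function $g_j$ maps the closed right half-plane into $\overline{D_j}$. Hence $|\phi\circ g_j|\leq1$ on this half-plane, and $|\phi\circ\tau_j|\leq1$ on $\overline\D$. The operator $A_j=I-\overline{\xi_j}T$ satisfies $\norm{e^{-tA_j}}\leq e^{-t}e^{t\norm T}\leq1$, and $M_j=\sup_t\norm{tA_je^{-tA_j}}$ is finite by (F1). Proposition \ref{Bounded}, (ii), therefore applies to $A_j+\varepsilon$ for every $\varepsilon>0$, with $M=M_j+1$. Letting $\varepsilon\to0$, we get
\begin{equation}\label{Local}
\norm{(\phi\circ\tau_j)(T)}=\norm{(\phi\circ g_j)(A_j)}\lesssim1.
\end{equation}

Next we claim that
\begin{equation}\label{Close}
|\phi(z)-\phi(\tau_j(z))|\lesssim|z-\xi_j|,\qquad z\in\overline{E_s}.
\end{equation}
The left-hand side is at most $2$, so we only need to consider $z$ close to $\xi_j$. The set $E_s$ approaches $\xi_j$ nontangentially. Hence there is $c>0$ such that $D(z,2c|z-\xi_j|)\subset D_j$ for all $z\in\overline{E_s}\setminus\{\xi_j\}$ close to $\xi_j$. By Cauchy's inequality, $|\phi'|\leq(c|z-\xi_j|)^{-1}$ on $D(z,c|z-\xi_j|)$. Since $\tau_j(z)=z+O(|z-\xi_j|^2)$, the claim follows.

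Let $L_1,\ldots,L_N$ be the Lagrange polynomials of degree $N-1$ associated with $E$. Thus $\sum_jL_j=1$, and $L_j$ vanishes on $E\setminus\{\xi_j\}$. We write
$$
\phi=\sum_{j=1}^NL_j\cdot(\phi\circ\tau_j)+\chi,\qquad\text{where}\quad\chi=\sum_{j=1}^NL_j\cdot(\phi-\phi\circ\tau_j).
$$
The function $\chi$ is entire, and $|\chi(z)|\lesssim\dist(z,E)$ on $\overline{E_s}$ by (\ref{Close}). Express $\chi(T)$ as a Dunford--Riesz integral over the boundary of $E_s\cup\bigcup_jD(\xi_j,\eta)$, and let $\eta\to0$. The contribution of the small arcs tends to $0$, by (F1) and because $\chi$ vanishes on $E$. Using (F1) again, we obtain
$$
\norm{\chi(T)}\leq\frac1{2\pi}\int_{\partial E_s}|\chi(z)|\,\norm{R(z,T)}\,|dz|\lesssim1.
$$
With (\ref{Local}), this shows that $\norm{\phi(T)}\lesssim1$.
\end{proof}

\begin{remark}
For $p\neq2$, it is classical that the shift on $\ell^p(\Z)$ is not polynomially bounded. So the Ritt$_E$ assumption cannot be dropped from the last assertion of Theorem \ref{Main}.
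\end{remark}

We end this section with a sufficient condition which involves neither positivity nor $R$-boundedness. Let
$$
W(T)=\bigl\{\ip{Tf}{|f|^{p-2}f}\,:\,\norm f_p=1\bigr\}
$$
be the numerical range of $T\in B(L^p)$. For $p=2$, the next statement is contained in a theorem of B. and F. Delyon \cite{DD}.

\begin{corollary}\label{NumRange}
Let $1<p<\infty$ and $T\in B(L^p)$. If $W(T)\subset\overline{\Delta_0}$ for some polygon $\Delta_0\subset\D$, then $T$ has a bounded polygonal functional calculus.
\end{corollary}

\begin{proof}
Enlarging $\Delta_0$ if necessary, we may assume that the finite set $E=\overline{\Delta_0}\cap\T$ is not empty. The spectrum lies in the closed convex hull of the numerical range, so $\sigma(T)\subset\D\cup E$. There is $\alpha\in(0,\frac\pi2)$ such that $1-\overline{\xi_j}\Delta_0\subset\Sigma_{\pi/2-\alpha}$ for all $\xi_j\in E$. By the Lumer--Phillips theorem, $\norm{e^{-zA_j}}\leq1$ for $z\in\Sigma_\alpha$. Hence $T$ is Ritt$_E$ by (F1), and the result follows from Corollary \ref{Sector} and (F3).
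\end{proof}

\section{Ritt$_E$ contractions without polygonal functional calculus}

We now show that the condition in Corollary \ref{Char} is not automatic.

\begin{theorem}\label{Counter}
Let $1<p<\infty$ with $p\neq2$, let $E\subset\T$ be finite and nonempty, and let $\varepsilon>0$. There is a Ritt$_E$ contraction $T$ on $L^p(0,1)$ such that:
\begin{itemize}
\item[(i)] $\sigma(T)\cap\T=E$ and $\sup_{n\geq0}\norm{T^n}_{\rm reg}\leq1+\varepsilon$;
\item[(ii)] $T$ is polynomially bounded;
\item[(iii)] $T$ is not $R$-Ritt$_E$ and has no bounded polygonal functional calculus.
\end{itemize}
\end{theorem}

We first construct contractions which are close to the expectation in $B(L^p)$, but which behave like a shift in $L^2$. We then let copies of them act on independent variables at different speeds. By the law of large numbers, $R$-bounds on the product space detect the behaviour in $L^2$.

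\subsection{A contractive perturbation of the expectation}
Let $\Omega=(-1,1)$, with $d\mu=dt/2$, and let $Pf=(\int f\,d\mu)1$.

\begin{proposition}\label{Block}
Let $p>2$, $n\geq1$ and $\gamma>0$. There is $V\in B(L^p(\Omega))$ such that:
\begin{itemize}
\item[(a)] $PV=VP=0$ and $\norm V_{\rm reg}\leq\gamma$;
\item[(b)] $S=P+V$ is a contraction on $L^p(\Omega)$;
\item[(c)] for every $\zeta\in\T$, there is $h\in L^\infty(\Omega)$ with $\norm h_2=1$ and $\norm{Sh-\zeta h}_2\leq2(n+1)^{-1/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
For $z\in\C$, put
$$
b(z)=\frac{|1+z|^p-1}p-\re z\qquad\text{and}\qquad Q(z)=\frac{(p-1)(\re z)^2+(\im z)^2}2.
$$
Then $Q^{1/2}$ is a real norm on $\C$, and $b(z)=Q(z)+O(|z|^3)$ at $0$. By (\ref{Y1}), $b(z)\geq c_p|z|^p$ for some $c_p>0$. Let $\vartheta=n/(n+1)$, and fix $\eta>0$ such that $\vartheta^2(1+2\eta)^3<1$. There are $\tau>0$ and $C_\eta>0$ such that
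\begin{align}
Q(z)&\leq(1+\eta)^2b(z),&&|z|\leq\tau,\label{b1}\\
b(z)&\leq(1+\eta)Q(z)+C_\eta|z|^p,&&z\in\C.\label{b2}
\end{align}

\emph{Step 1.} For $\ell>0$ and $0<a<e^{-\ell}$, consider
$$
I_a=\{t:a\leq|t|\leq e^\ell a\}\qquad\text{and}\qquad k_a(t)=\frac{\sgn t}{\sqrt{\ell|t|}}\,1_{I_a}(t).
$$
The function $k_a$ is real, has mean zero and satisfies $\norm{k_a}_2=1$. We claim that if $\ell$ is large enough, then for all $a$ and all $h\in L^p$,
\begin{equation}\label{Key}
Q\bigl(\ip h{k_a}\bigr)\leq(1+2\eta)^2\int_{I_a}b(h)\,d\mu.
\end{equation}
Let $\beta=\int_{I_a}b(h)\,d\mu$ and $G=I_a\cap\{|h|>\tau\}$. By the triangle inequality for $Q^{1/2}$, the Cauchy--Schwarz inequality and (\ref{b1}),
$$
Q\Bigl(\int_{I_a\setminus G}hk_a\,d\mu\Bigr)^{\frac12}\leq\int_{I_a\setminus G}Q(h)^{\frac12}|k_a|\,d\mu\leq(1+\eta)\beta^{\frac12}.
$$
Next, $\norm{h1_G}_p^p\leq\beta/c_p$ and $\mu(G)\leq\beta/(c_p\tau^p)$. Since $q<2$, rearrangement gives
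$$
\norm{k_a1_G}_q\leq\ell^{-\frac12}\Bigl(\int_0^{\mu(G)}t^{-\frac q2}dt\Bigr)^{\frac1q}=C(p)\,\ell^{-\frac12}\mu(G)^{\frac1q-\frac12}.
$$
By H\"older's inequality,
$$
\Bigl|\int_Ghk_a\,d\mu\Bigr|\leq C(p,\tau)\,\ell^{-\frac12}\beta^{\frac1p+\frac1q-\frac12}=C(p,\tau)\,\ell^{-\frac12}\beta^{\frac12}.
$$
This proves (\ref{Key}) for large $\ell$. We fix such an $\ell$.

\smallskip
\emph{Step 2.} Decreasing $\gamma$ if necessary, we may assume that
\begin{equation}\label{Choice}
\vartheta^2(1+2\eta)^3+C_\eta\gamma^p/c_p\leq1.
\end{equation}
By scaling, $\norm{k_a}_q\norm{k_{a'}}_p=C(p,\ell)(a/a')^{1/2-1/p}$. Hence we can choose $a_0<a_1<\cdots<a_n<e^{-\ell}$ so that the sets $I_{a_j}$ are disjoint and the functions $e_j=k_{a_j}$ satisfy
$$
\norm{e_j}_q\norm{e_{j+1}}_p\leq\gamma,\qquad0\leq j<n.
$$
Define
$$
Vf=\vartheta\sum_{j=0}^{n-1}\ip f{e_j}\,e_{j+1}.
$$
Since the $e_j$ have mean zero, $PV=VP=0$. The positive operator $f\mapsto\sum_j\ip f{|e_j|}|e_{j+1}|$ dominates $V$, and has norm at most $\gamma$ because the supports are disjoint. This proves (a).

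To prove (b), it suffices by homogeneity and density to consider $f=1+h$ with $Ph=0$. Then $Sf=1+Vh$, and
$$
\norm f_p^p=1+p\int b(h)\,d\mu,\qquad\norm{Sf}_p^p=1+p\int b(Vh)\,d\mu.
$$
Put $z_j=\ip h{e_j}$ and $\beta_j=\int_{I_{a_j}}b(h)\,d\mu$. H\"older's inequality gives $|z_j|^p\norm{e_{j+1}}_p^p\leq\gamma^p\beta_j/c_p$. By (\ref{b2}), (\ref{Key}) and (\ref{Choice}),
\begin{align*}
\int b(Vh)\,d\mu&=\sum_{j=0}^{n-1}\int b(\vartheta z_je_{j+1})\,d\mu\\
&\leq\sum_{j=0}^{n-1}\Bigl((1+\eta)\vartheta^2Q(z_j)+C_\eta|z_j|^p\norm{e_{j+1}}_p^p\Bigr)
\leq\sum_{j=0}^{n-1}\beta_j\leq\int b(h)\,d\mu.
\end{align*}
This proves (b).

Finally, the $e_j$ are orthonormal in $L^2$. The unit vector $h=(n+1)^{-1/2}\sum_{j=0}^n\zeta^{-j}e_j$ satisfies $Sh=\vartheta\zeta\bigl(h-(n+1)^{-1/2}e_0\bigr)$, which gives (c).
\end{proof}

\subsection{An infinite product}

\begin{proof}[Proof of Theorem \ref{Counter}]
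Property (ii) holds for any Ritt$_E$ contraction, by Theorem \ref{Main}, and the second assertion of (iii) follows from the first, by (F2). It suffices to treat $E=\{1\}$, since we can then use $\xi_1T\oplus\cdots\oplus\xi_NT$ on the $\ell^p$-sum of $N$ copies of $L^p(0,1)$. By taking adjoints, we may also assume that $p>2$. We work on $L^p(\Omega^\N)$, which is isometric to $L^p(0,1)$ as a Banach lattice.

Let
$$
C_0=\sup_{t>0}\sum_{l\geq1}2^{-l}t\exp(-2^{-l-1}t)<\infty,
$$
and choose $0<\gamma\leq\frac12$ with $e^{C_0\gamma}\leq1+\varepsilon$. For each $n\geq1$, let $S_n$ be the contraction given by Proposition \ref{Block} for $n$ and $\gamma$. Fix a sequence $(n(l))_{l\geq1}$ in which every positive integer occurs infinitely often. Let $S^{(l)}$ denote $S_{n(l)}$ acting on the $l$-th variable of $\Omega^\N$. These are commuting contractions. We define
\begin{equation}\label{DefA}
A=\sum_{l\geq1}2^{-l}\bigl(I-S^{(l)}\bigr)\qquad\text{and}\qquad T=e^{-A}.
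\end{equation}
For $t\geq0$, the operator $e^{-tA}$ is the norm convergent product of the contractions $\exp(-2^{-l}t(I-S^{(l)}))$. In particular, $T$ is a contraction.

Let us check that $T$ is Ritt and satisfies (i). If $S=P+V$ is one of the $S_n$, then for $s\geq0$,
$$
e^{-s(I-S)}=\bigl((1-e^{-s})P+e^{-s}I\bigr)+e^{-s}(e^{sV}-I)
$$
and $(I-S)e^{-s(I-S)}=e^{-s}e^{sV}(I-S)$. The first term in the display is a positive contraction. Hence
$$
\norm{e^{-s(I-S)}}_{\rm reg}\leq1+\gamma se^{-s/2}\qquad\text{and}\qquad\norm{s(I-S)e^{-s(I-S)}}\leq2se^{-s/2}.
$$
We apply this with $s=2^{-l}t$. Multiplying the first estimates and adding the second ones, we obtain
$$
\norm{e^{-tA}}_{\rm reg}\leq e^{C_0\gamma}\leq1+\varepsilon\qquad\text{and}\qquad\norm{tAe^{-tA}}\leq2C_0,\qquad t>0.
$$
In particular, $n\norm{T^n-T^{n+1}}\leq2C_0$ for all $n\geq1$. A power bounded operator with this property is Ritt, see e.g.\ \cite[Theorem 2.10]{BLM}. As $T1=1$, property (i) follows.

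Suppose now that $T$ is $R$-Ritt, so that the set (\ref{RittSet}) satisfies (\ref{Rbdd}) with some constant $K$. Fix $0<y<1$ and $n\geq1$. Let $h$ be given by Proposition \ref{Block}, (c), for $S_n$ and $\zeta=(1+iy)/|1+iy|$, and put $g=(1+iy-S_n)h$. Then
\begin{equation}\label{Small}
\norm g_2\leq|1+iy|-1+\frac2{\sqrt{n+1}}\leq\frac{y^2}2+\frac2{\sqrt{n+1}}.
\end{equation}
For every $l$ with $n(l)=n$, define $h_l(\omega)=h(\omega_l)$, $g_l(\omega)=g(\omega_l)$ and $z_l=1+i2^{-l}y$. Note that $1<|z_l|<2$. All the $S_m$ fix the constants, so $A$ acts on functions of $\omega_l$ alone as $2^{-l}(I-S_n)$. Therefore
\begin{equation}\label{Exact}
2^l(i2^{-l}y+A)h_l=g_l.
\end{equation}
Expanding the exponential, we deduce that $f_l=2^l(z_l-T)h_l$ satisfies $\norm{f_l-g_l}_p\leq C2^{-l}\norm h_p$, with an absolute constant $C$. Moreover, $(1-z_l)R(z_l,T)f_l=-iyh_l$. So for every finite set $\Lambda\subset\{l:n(l)=n\}$, inequality (\ref{Rbdd}) gives
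$$
y\,\Bignorm{\Bigl(\sum_{l\in\Lambda}|h_l|^2\Bigr)^{\frac12}}_p\leq K\Bignorm{\Bigl(\sum_{l\in\Lambda}|g_l|^2\Bigr)^{\frac12}}_p+KC\norm h_p.
$$
The $|h_l|^2$ are independent, identically distributed and bounded, and so are the $|g_l|^2$. We divide by $|\Lambda|^{1/2}$ and let $|\Lambda|\to\infty$. The law of large numbers gives $y=y\norm h_2\leq K\norm g_2$. Using (\ref{Small}) and letting $n\to\infty$, we arrive at $y\leq Ky^2/2$. This is false for small $y$, so $T$ is not $R$-Ritt.
\end{proof}

Recall that $A$ has maximal regularity if, for every $f\in L^p(\R_+;L^p)$, the mild solution of $u'+Au=f$, $u(0)=0$, satisfies $Au\in L^p(\R_+;L^p)$. The first bounded analytic semigroups on $L^p$ without this property were found by Kalton and Lancien \cite{KL}. The construction above provides contractive ones.

\begin{corollary}\label{NoMR}
Let $1<p<\infty$ with $p\neq2$. There is a bounded analytic semigroup $(e^{-tA})_{t\geq0}$ of contractions on $L^p(0,1)$ such that $A$ does not have maximal regularity. The operator $A$ has a bounded $\HI(\Sigma_\theta)$ functional calculus if and only if $\theta\geq\frac\pi2$.
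\end{corollary}

\begin{proof}
For $p>2$, take $A$ as in (\ref{DefA}). By (\ref{Exact}), we have $t(it+A)^{-1}g_l=yh_l$ for $t=2^{-l}y$. The end of the previous proof then shows that the set $\{t(it+A)^{-1}:t\in\R\setminus\{0\}\}$ is not $R$-bounded. By duality the same holds for $A^*$, which covers the case $p<2$. The $R$-boundedness of this set is necessary for maximal regularity \cite[Theorem 4.2]{W1}, and also for a bounded $\HI(\Sigma_\theta)$ functional calculus with $\theta<\frac\pi2$ \cite[Theorem 5.3]{KW}. The angles $\theta\geq\frac\pi2$ are given by Theorem \ref{Semigroup}.
\end{proof}

\begin{remark}
Corollary \ref{NoMR} shows that the angle in Theorem \ref{Semigroup}, (ii), is optimal. It also gives an operator on $L^p$ whose $\HI$ functional calculus is bounded, but only for angles strictly larger than its angle of sectoriality and bounded away from it. The first example of such a gap is due to Kalton \cite{Ka}, and examples on closed subspaces of $L^p$ are given in \cite{KLW}.
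\end{remark}

\begin{thebibliography}{99}

\bibitem{Bo} O. Bouabdillah, \emph{Square functions associated with Ritt$_E$ operators}, arXiv:2410.22006.

\bibitem{BLM} O. Bouabdillah and C. Le Merdy, \emph{Polygonal functional calculus for operators with finite peripheral spectrum}, Israel J. Math. (2024); arXiv:2203.05373. Statement numbers refer to the arXiv version.

\bibitem{CD} A. Carbonaro and O. Dragi\v cevi\'c, \emph{Functional calculus for generators of symmetric contraction semigroups}, Duke Math. J. 166 (2017), 937--974.

\bibitem{dL} R. de Laubenfels, \emph{Similarity to a contraction, for power-bounded operators with finite peripheral spectrum}, Trans. Amer. Math. Soc. 350 (1998), 3169--3191.

\bibitem{DD} B. Delyon and F. Delyon, \emph{Generalization of von Neumann's spectral sets and integral representation of operators}, Bull. Soc. Math. France 127 (1999), 25--41.

\bibitem{DE} L. Diening and F. Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. 20 (2008), 523--556.

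\bibitem{EGH} M. Egert, J. Giesselmann and M. Hoffmann, \emph{Quantitative maximal $L^p$-regularity for generators of real contraction semigroups}, arXiv:2610.23357.

\bibitem{Fa} S. Fackler, \emph{Regularity properties of sectorial operators: counterexamples and open problems}, arXiv:1407.1142.

\bibitem{GR} J. Garc\'ia-Cuerva and J. L. Rubio de Francia, \emph{Weighted norm inequalities and related topics}, North-Holland, 1985.

\bibitem{Haa} M. Haase, \emph{The functional calculus for sectorial operators}, Birkh\"auser, 2006.

\bibitem{HVVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach spaces, Volume II}, Springer, 2017.

\bibitem{Ka} N. J. Kalton, \emph{A remark on sectorial operators with an $H^\infty$-calculus}, Contemp. Math. 321 (2003), 91--99.

\bibitem{KL} N. J. Kalton and G. Lancien, \emph{A solution to the problem of $L^p$-maximal regularity}, Math. Z. 235 (2000), 559--568.

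\bibitem{KLW} N. J. Kalton, E. Lorist and L. Weis, \emph{Euclidean structures and operator theory in Banach spaces}, Mem. Amer. Math. Soc. 288 (2023).

\bibitem{KW} N. J. Kalton and L. Weis, \emph{The $H^\infty$-calculus and sums of closed operators}, Math. Ann. 321 (2001), 319--345.

\bibitem{LLM} F. Lancien and C. Le Merdy, \emph{On functional calculus properties of Ritt operators}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015), 1239--1250.

\bibitem{LR1} C. Le Merdy and M. N. Reshmi, \emph{Commuting families of polygonal type operators on Hilbert space}, arXiv:2407.12321.

\bibitem{LR2} C. Le Merdy and M. N. Reshmi, \emph{Connecting $H^\infty$-functional calculus and isometric dilations for commuting families of Ritt$_E$ operators}, arXiv:2606.28214.

\bibitem{MPR} S. Mondal, S. Palai and S. K. Ray, \emph{$H^\infty$ functional calculus for a commuting pair of Ritt$_E$ operators}, arXiv:2505.05788.

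\bibitem{PR} S. Palai and S. K. Ray, \emph{Maximal ergodic theorems for operators with finite peripheral spectrum}, arXiv:2606.16506.

\bibitem{W1} L. Weis, \emph{Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity}, Math. Ann. 319 (2001), 735--758.

\bibitem{W2} L. Weis, \emph{A new approach to maximal $L_p$-regularity}, in: Evolution equations and their applications in physical and life sciences, Lecture Notes in Pure and Appl. Math. 215, Dekker, 2001, 195--214.

\end{thebibliography}

\end{document}
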